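\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\def \CPb {\overline{\mathbf{CP}}{}^{2}}
\def \CP {\mathbf{CP}{}^{2}}
\def \R {\mathbf{R}}
\def \Q {\mathbf{Q}}
\def \Z {\mathbf{Z}}
\def \Sig{\Sigma}
\def \vp {\varphi}
\def \a {\alpha}
\def \g {\gamma}
\def \bd {\partial}
\def \x {\times}
\def \sm {\smallsetminus}
\def \C {\subset}
\def \DD {\Delta}

\begin{document}

\baselineskip.5cm
\title{Covers of Exotic Aspherical $4$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} By surgering a single nullhomologous torus we obtain infinitely many smooth structures on a closed aspherical $4$-manifold, all with the same double cover. A companion construction gives closed $4$-manifolds which are homeomorphic, are not diffeomorphic, and are covered by the standard $\R^4$.
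\end{abstract}
\maketitle

\section{Introduction}\label{Intro}

The classical exotic aspherical manifolds are the fake tori of dimension at least $5$. Their exotic nature disappears on passing to covers: each is finitely covered by the standard torus, and hence is covered by standard Euclidean space \cite[Chapter 15A]{W}. Closed aspherical examples in dimension $4$ came only in 2024, when Davis, Hayden, Huang, Ruberman, and Sunukjian \cite{DHHRS} applied the reflection group trick to a cork twist. (The trick has since produced exotic diffeomorphisms as well \cite{KLMM}.) They tell their manifolds apart by the genera of surfaces in an infinite cover. They conjecture that neither universal cover is even homeomorphic to $\R^4$, and they leave open whether the two universal covers are diffeomorphic.

This raises the question of whether exotic aspherical $4$-manifolds can behave as fake tori do. Can they have a finite cover in common? Can they be covered by the standard $\R^4$? We shall see that both answers are yes.

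\begin{thm}\label{one} Let $G$ be a nontrivial finite group. There are a closed orientable aspherical $4$-manifold $M$, a nullhomologous torus $T\C M$, and a regular $G$-cover $N\to M$ with the following property. The manifolds $M_n$, $n\ge0$, obtained by $1/n$ surgery on $T$ are homeomorphic to $M$ and pairwise nondiffeomorphic, and their corresponding $G$-covers are all diffeomorphic to $N$.
\end{thm}

\begin{thm}\label{two} For every $r$ there are $r$ closed orientable $4$-manifolds which are homeomorphic and pairwise nondiffeomorphic, and whose universal covers are all diffeomorphic to the standard $\R^4$.
\end{thm}

These can be read as statements about group actions on a fixed smooth manifold.

\begin{cor} Every nontrivial finite group has infinitely many free smooth actions on some closed aspherical $4$-manifold which are topologically conjugate but smoothly inequivalent. For every $r$, some group has $r$ free, properly discontinuous, cocompact smooth actions on the standard $\R^4$ which are topologically conjugate but smoothly inequivalent.
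\end{cor}

\noindent Ue \cite{U} found exotic free actions of finite groups on $4$-manifolds which split as connected sums. The exotic actions on irreducible manifolds in \cite{FSS} and \cite{JT} have fixed surfaces. Ours are free, and an aspherical manifold is irreducible.

The idea comes from the way Fintushel and Stern \cite{FS} reduce six surgeries on $\CP\#\,3\,\CPb$ to one. A surgery which can be undone near an embedded disk does nothing except re-embed whatever crosses that disk. Their tori are arranged in a cycle, and the surgeries can be undone one after another until the cycle closes up. We use a cycle of length one: a torus, taken from Gompf's infinite order cork \cite{G}, whose disk runs into itself. A covering space opens up this self-intersection, and then every surgery can be undone. For Theorem~\ref{two} we treat the handles of Akbulut's cork in the same way. Our use of the reflection group trick follows \cite{DHHRS}, except that for Theorem~\ref{one} genus is replaced by the divisibility of Seiberg-Witten invariants.

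\section{Surgery on tori}\label{Tori}

Manifolds are smooth and oriented, but diffeomorphisms and embeddings need not preserve orientation. In dimension $4$ the smooth and PL categories agree, and we pass between them freely.

Let $T$ be a torus in the interior of a $4$-manifold $X$, with a framed tubular neighborhood $N_T$ and meridian $\mu_T$. Let $b$ be a nonseparating simple loop on $T$, with pushoff $S^1_b\C\bd N_T$. We write $X_n$ for the result of {\it $1/n$ surgery}, in which $T^2\x D^2$ is glued to $X\sm N_T$ so as to kill $\mu_T+nS^1_b$. In particular, $X_0=X$.

Suppose that $X$ is closed and simply connected with $b^+>1$, that $T$ is nullhomologous, and that $S^1_b$ is nullhomologous in $X\sm N_T$. We identify $H^2(X;\Z)$ with $H^2(X_n;\Z)$ by matching classes which have the same restriction to $X\sm N_T$. The formula of Morgan, Mrowka, and Szab\'o \cite{MMS}, in the form used in \cite[\S3]{FS}, is
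\begin{equation}\label{MMS}
SW_{X_n}(K)=SW_X(K)+n\sum_{K'} SW_{X'}(K').
\end{equation}
Here $X'$ is the result of the surgery which kills $S^1_b$, and $K'$ runs over the characteristic classes of $X'$ which agree with $K$ on $X\sm N_T$. We shall not need to know the value of the sum.

We use two more facts about a closed simply connected $X$ with $b^+>1$. First, the adjunction inequality \cite[\S2.4]{GS} gives
\begin{equation}\label{adj}
SW_X(K)\ne0\ \Longrightarrow\ K\cdot\a=0\ \text{ for every embedded torus $\a$ of square $0$.}
\end{equation}
Second, connected sum with a homotopy $4$-sphere does not change the Seiberg-Witten invariants \cite{KMT}.

\section{Homotopy circles}\label{Circles}

A contractible piece lifts to every cover, so we work with the next simplest thing. A {\it homotopy circle} is a compact $4$-manifold $V$ which is homotopy equivalent to $S^1$ and is built from handles of index at most $2$. Its boundary is connected, and $\pi_1(\bd V)\to\pi_1(V)$ is onto. A {\it replacement} for $V$ is a homotopy circle $V^*$ with the same boundary, such that suitable generators of $H^1(V;\Z)$ and $H^1(V^*;\Z)$ have the same restriction to that boundary.

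\begin{lem}\label{homeo} If $V^*$ is a replacement for $V$, then the identity map of the boundary extends to a homeomorphism $V^*\to V$.
\end{lem}

\begin{proof} There are homotopy equivalences $V\to S^1$ and $V^*\to S^1$ which agree on the boundary. Hence the identity of the boundary extends to a homotopy equivalence $V^*\to V$. By \cite[\S11.5]{FQ}, a homotopy equivalence of compact aspherical $4$-manifolds with poly-(finite or cyclic) fundamental group, which is a homeomorphism on the boundary, is homotopic rel boundary to a homeomorphism.
\end{proof}

If $V\C X$, we write $X^*=(X\sm V)\cup V^*$. The lemma gives a homeomorphism $X^*\to X$ which is the identity outside $V^*$, and we use it to identify homology and cohomology. Since $H^2(V,\bd V)\cong H_2(V)=0$, a class in $H^2(X;\Z)$ is determined by its restriction to $X\sm V$. So when $V^*$ comes from a torus surgery inside $V$, this identification agrees with that of \S\ref{Tori}.

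Here is the homotopy circle for Theorem~\ref{one}. Let $Y$ be the exterior of the figure-eight knot, let $Y'\C Y$ be the complement of an open collar of $\bd Y$, and let $I=[-1,1]$. Put
\[ A=I\x Y,\qquad T=\{0\}\x\bd Y'. \]
Give $T$ the product framing, and let $b$ be the longitude of the knot. Then $T$ bounds $\{0\}\x Y'$, and $S^1_b$ bounds a Seifert surface in a parallel copy of $Y'$.

To perform $1/n$ surgery on $T$, one can cut $A$ along $I\x\bd Y'$ and reglue by a twist which turns $\{s\}\x\bd Y'$ through $\pm n$ full rotations in the direction of $b$ as $s$ crosses $I$. This twist extends as a product over the collar. Thus there is a diffeomorphism
\begin{equation}\label{An} A_n\to A\quad\text{which is the identity on $\bd I\x Y$.} \end{equation}

Let $C(m)$ be $A$ with a $2$-handle attached along a meridian in $\{1\}\x Y'$ with framing $m$. The manifold $C(0)$ is the $4$-ball. Gompf \cite[\S2]{G} embeds $C(-1)$ in the elliptic surface $E(2)$, with $T$ in a neighborhood of a regular fiber $F$, and shows that $1/n$ surgery on $T$ is knot surgery on $F$ using the $\pm n$-twist knot.

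Blow up a point on the core of the $2$-handle. This embeds $C(-2)$ in $Z=E(2)\#\,\CPb$. Let $K$ be the Poincar\'e dual of $2F+e$, where $e$ is the exceptional class. The Alexander polynomial of the $\pm n$-twist knot has leading coefficient $\pm n$, so the knot surgery formula \cite{KL4M} and the blowup formula give $SW_{Z_n}(K)=\pm n$ for $n\ge1$. Smoothing the union of a section and a fiber of $E(2)$ gives a torus $\a\C Z$. Altogether we have
\begin{equation}\label{Zn} \a^2=0,\qquad K\cdot\a=2,\qquad SW_{Z_n}(K)=\pm n\quad (n\ge1). \end{equation}

Now put a small kink in the core of the $2$-handle of $C(-2)$. A kink creates one double point and changes the framing which extends over the normal bundle by $\pm2$, according to its sign. Choose the sign which changes $-2$ to $0$, and let $V\C Z$ be the union of $A$ with a neighborhood of the resulting immersed disk. Then $V$ is the image of an immersion
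\[ \vp: B^4=C(0)\to Z \]
which is the identity on $A$, and which is injective except that it plumbs together two disjoint bidisks in the $2$-handle.

\begin{prop}\label{V} The manifold $V$ is a homotopy circle, and $\pi_1(V)$ is generated by the double point loop. Each $V_n$ is a replacement for $V$.
\end{prop}

\begin{proof} Up to homotopy, $V$ is a ball with two points identified. It is built from handles of index at most $2$, because $A$ is, and a self-plumbed $2$-handle consists of a $1$-handle and a $2$-handle. The map $\pi_1(A)\to\pi_1(V)$ factors through $\pi_1(B^4)$, so there is a homotopy equivalence $V\to S^1$ which is constant on $A$. The diffeomorphism \eqref{An} extends by the identity to a diffeomorphism $V_n\to V$. Composing the two gives a homotopy equivalence $V_n\to S^1$ which agrees with the first one on the boundary.
\end{proof}

\section{Chambers}\label{Chambers}

Our next task is to enlarge a homotopy circle so that it carries a homology class on which a basic class can be evaluated, while keeping it aspherical. In this section and the next, $V$ is any homotopy circle in any closed $4$-manifold $Z$, and $\a\C Z$ is any torus of square $0$.

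By general position with respect to the cores of the handles of $V$, we may isotope $\a$ so that it meets $V$ in $k$ disjoint properly embedded disks. Pushing fingers of $\a$ into $V$ makes $k$ as large as we please, and we take $k\ge1$. Let $\a^\circ$ be the part of $\a$ outside $V$, and let
\[ Q=V\cup(\a^\circ\x D^2) \]
be the union of $V$ with a neighborhood of $\a$. Then
\begin{equation}\label{Q} Q\simeq V\vee T^2\vee\bigvee^{k-1}S^1. \end{equation}
So $Q$ is aspherical, and $\a$ generates $H_2(Q)$. It is built from handles of index at most $2$, so $\bd Q$ is connected and $\pi_1(\bd Q)\to\pi_1(Q)$ is onto.

Choose disjoint loops $\g_1,\dots,\g_s$ in $\bd Q$ which, joined to the base point, give nontrivial elements generating $\pi_1(Q)$. In an outer collar of $Q$, the loop $\g_i$ has a neighborhood $S^1\x D^2\x[0,1]$. Take an arc in $D^2\x[0,1]$ with both ends in $D^2\x\{0\}$, and add to $Q$ a neighborhood of $S^1$ times this arc. This is a round $1$-handle. Closing up the arc in $D^2\x\{0\}$ gives a torus $\theta_i$ of square $0$, and up to homotopy we have glued $\theta_i$ to $Q$ along $\g_i$. Let $P\C Z$ be the result of adding all $s$ round handles, followed by a thin collar so that $V$ lies in the interior. We push the $\theta_i$ off $V$. Since $P$ lies in a collared copy of $Q$, it retracts onto $Q$.

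\begin{prop}\label{P} The manifold $P$ has connected boundary and the following properties.
\begin{enumerate}
\item[1.] It is aspherical, and $\pi_1(P)$ is generated by subgroups isomorphic to $\Z^2$.
\item[2.] The tori $\a,\theta_1,\dots,\theta_s$ form a basis of $H_2(P;\Z)$.
\item[3.] It embeds in a homotopy $4$-sphere.
\end{enumerate}
Given a nontrivial finite group $G$, we can choose $P$ so that there is an epimorphism $\pi_1(P)\to G$ which is nontrivial on $\pi_1(V)$.
\end{prop}

\begin{proof} The boundary is connected because there are no handles of index greater than $2$. The group $\pi_1(Q)$ is torsion-free, so each $\g_i$ is $\pi_1$-injective in both $Q$ and $\theta_i$. By Whitehead's theorem \cite[Theorem 1B.11]{H}, $P$ is aspherical, and $Q$ and the $\theta_i$ are $\pi_1$-injective in $P$. The groups $\pi_1(\theta_i)$ generate $\pi_1(P)$, which proves (1). Statement (2) follows from the Mayer-Vietoris sequence.

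For (3) it is enough to embed $Q$. The double $V\cup-V$ has fundamental group $\Z$ and Euler characteristic $0$, so its second homology vanishes. Reflect the disks $\a\cap V$ into $-V$, tube the reflected disks together compatibly with orientations, and add a trivial handle. This gives a torus $\a'$ in the double with $\a'\cap V=\a\cap V$. Outside $V$, both $\a$ and $\a'$ are connected oriented surfaces of genus one, with the same oriented boundary. The disks $\a\cap V$ frame their normal bundles along this boundary, and both relative Euler numbers are $0$, because $\a^2=(\a')^2=0$. Hence the identity of $V$ extends to an embedding of $Q$ in the double. A loop which generates the fundamental group of the double can be chosen in $-V$ and disjoint from $\a'$, and so disjoint from $Q$. Surgery on this loop gives a simply connected manifold of Euler characteristic $2$ which contains $Q$.

For the last statement, take $k-1$ to be at least the order of $G$, and use \eqref{Q} together with the retraction $P\to Q$.
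\end{proof}

If $V^*$ is a replacement for $V$, then $P^*\C Z^*$ is homeomorphic to $P$, and it too embeds in a homotopy sphere. The tori $\theta_i$ are still smoothly embedded in $P^*$. The class $\a$, however, need no longer be represented by a smooth torus.

\section{Reflection}\label{Reflection}

We now recall the construction of Davis \cite{D1,D2}; a convenient account is in \cite[\S3]{DHHRS}. By \cite{PS}, $\bd P$ has flag triangulations, with arbitrarily many vertices, in which every cycle of length $4$ has a diagonal. Fix one, with $v$ vertices, and let $W$ be its right-angled Coxeter group. This group is word hyperbolic \cite[Corollary 12.6.3]{D2}, so it contains no $\Z^2$. Reflecting $P$ in the $3$-cells dual to the vertices gives a $4$-manifold $D$ which is a union of {\it chambers} $wP$, $w\in W$. We need two facts about it.

\begin{enumerate}
\item[1.] The chambers can be listed as $X_1,X_2,\dots$ so that $X_{j+1}$ meets $D_j=X_1\cup\dots\cup X_j$ in a $3$-ball which lies in the boundary of each.
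\item[2.] The commutator subgroup $W_0$ of $W$ is torsion-free, has index $2^v$, and acts freely on $D$, preserving orientation. The closed manifold $M=D/W_0$ is a union of $2^v$ embedded chambers, and it retracts onto each of them.
\end{enumerate}

\noindent By the first fact, $D_j$ is a boundary connected sum of copies of $\pm P$. Hence $\pi_1(D)$ is the free product of the fundamental groups of the chambers, $H_2(D)$ is the direct sum of their second homology groups, and $D$ and $M$ are aspherical.

Now replace $V$ by $V^*$ in some of the chambers of $M$. We get a manifold $M^*$ homeomorphic to $M$, with a cover $D^*$ whose chambers are copies of $P$ and $P^*$. The first fact still holds for $D^*$, since nothing has changed near the boundaries of the chambers. The next two lemmas adapt arguments of \cite[\S\S4,\,5]{DHHRS}.

\begin{lem}\label{lift} The group $\pi_1(D)$ is the subgroup of $\pi_1(M)$ generated by all subgroups isomorphic to $\Z^2$. Consequently, a diffeomorphism between any two of the manifolds $M^*$ lifts to a diffeomorphism between their covers $D^*$.
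\end{lem}

\begin{proof} By Proposition~\ref{P}, $\pi_1(D)$ is generated by such subgroups. Conversely, let $H\C\pi_1(M)$ be isomorphic to $\Z^2$. It cannot inject into $W_0$, so it contains a nontrivial element of $\pi_1(D)$. Represent this element by a loop $c$ in some $D_j$.

Suppose that an element of $H$ has nontrivial image $w\in W_0$. Since $H$ is abelian, $w^ic$ is freely homotopic to $c$ in $D$ for every $i$. Since $w$ has infinite order, we can choose $i$ so that $w^iD_j$ has no chamber in common with $D_j$. Retracting each later chamber into the ball along which it is attached defines a retraction $D\to D_j$ which is nullhomotopic on every chamber outside $D_j$. The fundamental group of $w^iD_j$ is generated by conjugates of the groups of its chambers, so the retraction kills $w^ic$. But it fixes $c$. Thus $c$ is nullhomotopic, a contradiction. Hence $H\C\pi_1(D)$.
\end{proof}

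\begin{lem}\label{embed} Let $X$ be a chamber of $D^*_j$ which is a copy of $P^*$. There are a homotopy $4$-sphere $\Sig$ and an embedding $D^*_j\to Z^*\#\,\Sig$ whose map on $H_2$ agrees with that of $P^*\C Z^*$ on $H_2(X)$, and is zero on the homology of every other chamber.
\end{lem}

\begin{proof} Orient $D^*$ so that $X$ is $+P^*$. Embed $X$ in $Z^*$, and embed each of the other chambers of $D_j^*$, with its orientation, in a homotopy sphere. The boundary connected sum of these submanifolds embeds in the connected sum of the ambient manifolds.
\end{proof}

\section{The basic class}\label{Basic}

We return to the manifolds $V$ and $Z$ and the torus $\a$ of \S\ref{Circles}, and we form $P$ and $M$ from them. Let $M_n$ be the result of $1/n$ surgery on the copy of $T$ in one chamber of $M$. By Proposition~\ref{V} and Lemma~\ref{homeo}, $M_n$ is homeomorphic to $M$.

We distinguish these manifolds without computing any invariant of $M_n$ itself. The point is that $P_n$ leaves a mark on every closed manifold which contains it.

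\begin{lem}\label{divide} Suppose that $P_n$ is embedded, with either orientation, in a closed simply connected $4$-manifold $S$ with $b^+>1$. If a characteristic class $L$ of $S$ is nonzero on $H_2(P_n)$, then $SW_S(L)$ is a multiple of $n$. In particular, it is $0$ if $n=0$.
\end{lem}

\begin{proof} Let $S^\circ$ be the result of replacing $P_n$ by $P$. It is homeomorphic to $S$, and $S$ is obtained from it by $\pm1/n$ surgery on $T$. The class $L$ is nonzero on $H_2(P)$, which is generated by tori of square $0$. So $SW_{S^\circ}(L)=0$ by \eqref{adj}. Now apply \eqref{MMS}.
\end{proof}

\begin{prop}\label{distinct} The manifolds $M_n$, $n\ge0$, are pairwise nondiffeomorphic.
\end{prop}

\begin{proof} Suppose that $m\ge1$ and that there is a diffeomorphism $M_n\to M_m$. Let $D'$ and $D''$ be the covers of $M_n$ and $M_m$ which correspond to $D$. By Lemma~\ref{lift}, the diffeomorphism lifts to a diffeomorphism $f:D'\to D''$.

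Choose a chamber $X$ of $D''$ which is a copy of $P_m$, and let $\a_X\in H_2(X)$ be its copy of the class $\a$. We can write
\[ \a_X=\sum_i f_*(x_i), \]
where the $x_i$ are carried by finitely many chambers $X_i'$ of $D'$. Choose $j$ so that the interior of $D''_j$ contains $X$ and all the $f(X_i')$. The equation then holds in $H_2(D_j'')$, which injects into $H_2(D'')$.

By Lemma~\ref{embed}, $D''_j$ embeds in $S=Z_m\#\,\Sig$. By \eqref{Zn}, $SW_S(K)=\pm m$ and $K\cdot\a_X=2$. Hence $K\cdot f_*(x_i)\ne0$ for some $i$. So the chamber $X_i'$, which is a copy of $P_0$ or of $P_n$, is embedded in $S$, and $K$ is nonzero on its second homology. Since $m\ne0$, Lemma~\ref{divide} shows that $n\ne0$ and that $n$ divides $m$. By symmetry, $n=m$.
\end{proof}

\section{Unwrapping the torus}\label{Unwrap}

It remains to see that the surgery can be undone in a cover. The following lemma plays the part which the $0$-vanishing cycle plays in \cite{FS}.

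\begin{lem}\label{ball} The result of $1/n$ surgery on $T$ in $B^4=C(0)$ is diffeomorphic to $B^4$ by a map which is the identity on the boundary.
\end{lem}

\begin{proof} The diffeomorphism \eqref{An} extends by the identity over the $2$-handle, so the surgered manifold is a $4$-ball. Every diffeomorphism of $S^3$ extends over $B^4$ by Cerf's theorem \cite{Ce}, so we can correct the map on the boundary.
\end{proof}

This does not make the surgery trivial in $M$, because the ball $\vp(B^4)$ is only immersed there.

\begin{proof}[Proof of Theorem~\ref{one}] Choose $P$ with an epimorphism $\pi_1(P)\to G$ which is nontrivial on $\pi_1(V)$. Composing it with the retraction of $M$ onto the chamber containing $T$ defines a regular $G$-cover $N\to M$. Since $B^4$ is simply connected, $\vp$ has lifts
\[ \vp_1,\dots,\vp_d:B^4\to N,\qquad d=|G|. \]
The double point loop has nontrivial image in $G$, so each $\vp_i$ is an embedding. Put $B_i=\vp_i(B^4)$ and $T_i=\vp_i(T)$. The balls $B_i$ overlap, but they do so only in their $2$-handles. Thus $B_i$ is disjoint from $\vp_j(A)$, and so from a neighborhood of $T_j$, whenever $j\ne i$.

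Let $N^{(i)}$ be the result of $1/n$ surgery on $T_1,\dots,T_i$. These surgeries do not touch $B_{i+1}$, which is therefore an embedded ball in $N^{(i)}$. The next surgery takes place inside it. By Lemma~\ref{ball}, $N^{(i+1)}$ is diffeomorphic to $N^{(i)}$, and it follows that $N^{(d)}$ is diffeomorphic to $N$.

The manifold $N^{(d)}$ is a regular $G$-cover of $M_n$. It agrees with $N$ over $M\sm V$, and $\pi_1(M\sm V)\to\pi_1(M_n)$ is onto. Hence it is the cover which corresponds to $N$ under the homeomorphism $M_n\to M$. Together with Proposition~\ref{distinct}, this proves the theorem.
\end{proof}

\section{$\R^4$}\label{R4}

For Theorem~\ref{two} we need a homotopy circle whose handles, although they fail to cancel, do cancel in the universal cover. We begin by making this precise.

Consider a compact connected $4$-manifold built from handles of index at most $2$, and lift the handles to the universal cover. We count geometrically the number of times a $2$-handle runs over a $1$-handle. Say that a $2$-handle $h$ is {\it paired} with a $1$-handle $y$ if there are lifts $\tilde h$ and $\tilde y$, and a deck transformation $g$ of infinite order, such that $\tilde h$ runs exactly once over $g\tilde y$ and runs over no lift of $y$ other than $\tilde y$ and $g\tilde y$. Call the handle decomposition {\it triangular} if its $2$-handles can be listed as $h_1,h_2,\dots$, with $h_i$ paired with a $1$-handle $y_i$, so that $h_i$ does not run over $y_j$ when $i<j$. This property is preserved by reversing orientation and by boundary connected sum. The next lemma is a handlebody form of the collapsing criterion for diagrammatically reducible complexes \cite{CT}.

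\begin{lem}\label{cancel} If a manifold has a triangular handle decomposition, then every compact subset of its universal cover lies in a submanifold diffeomorphic to a boundary connected sum of finitely many copies of $S^1\x B^3$ (possibly a ball).
\end{lem}

\begin{proof} The subset lies in a finite connected subhandlebody $U$ of the cover. If $U$ has $2$-handles, let $i$ be the largest index for which it contains a lift of $h_i$. Let $\tilde h$, $\tilde y$, and $g$ be as in the pairing of $h_i$ with $y_i$. Since $g$ has infinite order, there is a deck transformation $x$ such that $U$ contains $x\tilde h$ but not $xg\tilde h$. These are the only lifts of $h_i$ which can run over $xg\tilde y$, and $x\tilde h$ does so exactly once. No $2$-handle of smaller index runs over it. Thus $x\tilde h$ cancels $xg\tilde y$, and $U$ is diffeomorphic to the subhandlebody obtained by deleting both. Continue until no $2$-handles remain.
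\end{proof}

Akbulut's cork \cite{A} is described by a link $L_1\cup L_2$ of two unknots with linking number $\pm1$, where $L_1$ is a dotted circle and $L_2$ has framing $0$. It embeds in $3\,\CP\#\,20\,\CPb$ in such a way that exchanging the dot and the $0$ produces $E(2)\#\,\CPb$; see \cite[\S9.3]{GS}. From now on we write
\[ Z=3\,\CP\#\,20\,\CPb,\qquad Z^*=E(2)\#\,\CPb. \]

Choose embedded disks $\DD_1$ and $\DD_2$ in $S^3$, bounded by $L_1$ and $L_2$ and in general position. Their intersection consists of circles, ribbon arcs, and clasp arcs. Only the clasps contribute to the linking number, so some clasp has the same sign as the linking number. A regular neighborhood of this clasp arc is a $3$-ball whose boundary meets $\DD_1$ and $\DD_2$ in two disjoint arcs. Let $L_0$ be a circle on this boundary sphere which separates the two arcs. It is disjoint from $\DD_1\cup\DD_2$, and it bounds a disk on either side of itself in the sphere. One of these disks misses $\DD_1$ and meets $L_2$ in two points. The other misses $\DD_2$ and meets $L_1$ in two points. In particular, $L_0\cup L_1$ and $L_0\cup L_2$ are unlinks.

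Let $V$ be obtained by dotting $L_0$ and $L_1$ and giving $L_2$ framing $0$. Let $V^*$ be obtained by dotting $L_0$ and $L_2$ and giving $L_1$ framing $0$.

\begin{prop}\label{Vstar} The manifold $V$ is a homotopy circle, $V^*$ is a replacement for it, and both have triangular handle decompositions. There is an embedding $V\C Z$ for which replacing $V$ by $V^*$ gives $Z^*$.
\end{prop}

\begin{proof} Let $t$ and $y$ denote the $1$-handles of $V$ given by $L_0$ and $L_1$. We read off the attaching word of the $2$-handle from the intersections of $L_2$ with $\DD_1$ and with the disk for $L_0$ which misses $\DD_1$. The curve $L_2$ enters the $3$-ball through the latter disk, crosses $\DD_1$ once, and leaves through the same disk. So, with suitable orientations, the unreduced word is
\[ t\,y\,t^{-1}\,y^{\epsilon_1}\cdots y^{\epsilon_\ell},\qquad \epsilon_i=\pm1 . \]
By our choice of clasp, $\sum\epsilon_i=0$. The word thus reduces to a conjugate of $y$. Hence $V\simeq S^1$, with $t$ generating $\pi_1(V)$ and $y$ trivial. A lift of the $2$-handle runs once over $t\tilde y$, and all of its other passages over lifts of $y$ are over $\tilde y$. So the $2$-handle is paired with $y$. The same argument applies to $V^*$, because the two ends of a clasp have the same sign.

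The common boundary of $V$ and $V^*$ is $0$-surgery on $L_0\cup L_1\cup L_2$. Its first homology is infinite cyclic and is generated by the meridian of $L_0$, which also generates $H_1(V)$ and $H_1(V^*)$. So $V^*$ is a replacement for $V$. Attaching a $2$-handle along this meridian cancels $L_0$. It turns $V$ into the cork and $V^*$ into the twisted cork, which gives the last statement.
\end{proof}

Let $K$ be the Poincar\'e dual of the exceptional class of $Z^*$, so that $SW_{Z^*}(K)=\pm1$, and view it as a nonzero class on $Z$. Sums and differences of a line in a copy of $\CP$ and a line in a copy of $\CPb$ are represented by spheres of square $0$, and they span $H_2(Z;\Q)$. So $K$ is nonzero on one of these spheres. Adding a trivial handle to it gives a torus $\a\C Z$ with $\a^2=0$ and $K\cdot\a\ne0$. Use this $V$ and this $\a$ to form $P$, $P^*$, and $M$.

\begin{lem}\label{Ptri} Both $P$ and $P^*$ have triangular handle decompositions.
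\end{lem}

\begin{proof} Start with the decomposition of $V$ or $V^*$, whose $2$-handle will be $h_1$. The element $t$ still has infinite order in the larger manifold, so $h_1$ is still paired with $y_1=y$.

Relative to its boundary, $\a^\circ$ is built from $1$-handles and a single $2$-handle, which runs twice over each of them. Each of these $1$-handles has a dual loop in $\a^\circ$, which crosses it once and otherwise stays in the $2$-handle. The dual loops generate $\pi_1(\a)$, so one of them has infinite order in $\pi_1(P)\cong\pi_1(P^*)$. Crossing with $D^2$, the $2$-handle becomes $h_2$ and the $1$-handle dual to this loop becomes $y_2$. The two lifts of $y_2$ over which a lift of $h_2$ runs differ by a conjugate of the dual loop or its inverse. So $h_2$ is paired with $y_2$.

Likewise, the round handle along $\g_i$ consists of a $1$-handle $y_{2+i}$ and a $2$-handle $h_{2+i}$ which runs over it twice. The two passages differ by $\g_i$, which has infinite order.

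Each $y_j$ is attached after $h_1,\dots,h_{j-1}$. Putting the handles in order of index only adds passages of later $2$-handles over earlier $1$-handles. Hence the decomposition is triangular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}] Choose the triangulation of $\bd P$ so that $2^v\ge r$. For $0\le q\le2^v$, let $M^{[q]}$ be the result of replacing $V$ by $V^*$ in $q$ of the chambers of $M$. These manifolds are all homeomorphic to $M$. Fix $q$, let $D^*$ be the cover of $M^{[q]}$ corresponding to $D$, and let $\widetilde M$ be the universal cover.

We first show that $\widetilde M$ is standard. A compact connected subset $\Omega$ of $\widetilde M$ projects into some $D^*_j$. Since $D_j^*$ is $\pi_1$-injective in $D^*$, the set $\Omega$ lies in a copy of the universal cover of $D_j^*$. Now $D_j^*$ is a boundary connected sum of copies of $\pm P$ and $\pm P^*$. By Lemmas~\ref{Ptri} and \ref{cancel}, $\Omega$ lies in a regular neighborhood of a finite graph in $\widetilde M$.

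Because $\widetilde M$ is simply connected, this graph can be homotoped into a small ball. In dimension $4$ a generic homotopy of a graph is an isotopy. So an ambient isotopy carries the graph, and then its regular neighborhood, into the interior of the ball. Thus every compact subset of $\widetilde M$ lies in the interior of a smoothly embedded $4$-ball, and $\widetilde M$ is a union of balls, each in the interior of the next. By the disk theorem, each of these inclusions is standard. Hence $\widetilde M$ is diffeomorphic to $\R^4$.

Next we recover $q$ from the smooth manifold $M^{[q]}$. Let $\mathcal T\C H_2(D^*;\Q)$ be the span of the classes of smoothly embedded tori of square $0$. By Proposition~\ref{P}, $\mathcal T$ contains the second homology of every chamber which is a copy of $P$, and it contains the tori $\theta_i$ in every chamber. So $H_2(D^*;\Q)/\mathcal T$ is spanned by the classes $\a_X$, where $X$ runs over the chambers which are copies of $P^*$.

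For each such $X$, let $K_X$ be the linear function on $H_2(D^*;\Q)$ which equals $K$ on $H_2(X;\Q)$ and vanishes on the other chambers. Any torus lies in some $D^*_j$, so Lemma~\ref{embed} and \eqref{adj} show that $K_X$ vanishes on $\mathcal T$. Since $K_X(\a_X)\ne0$, the classes $\a_X$ form a basis of $H_2(D^*;\Q)/\mathcal T$. The deck group $W_0$ permutes this basis with $q$ orbits. Thus $q$ is the dimension of the space of coinvariants of $H_2(D^*;\Q)/\mathcal T$ under the deck group. By Lemma~\ref{lift}, this number depends only on the diffeomorphism type of $M^{[q]}$.
\end{proof}

The corollary follows by transporting the deck transformations to $N$, or to $\R^4$, by the diffeomorphisms we have found. The homeomorphisms between the quotients lift to topological conjugacies, while a smooth equivalence would induce a diffeomorphism of the quotients.

We note that the two theorems use different manifolds. We do not know whether a single closed $4$-manifold can have infinitely many smooth structures which are covered by the standard $\R^4$. Nor does our method apply to $T^4$ or to a closed hyperbolic $4$-manifold, since we build the manifold around the homotopy circle rather than finding the homotopy circle in a given manifold.

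\end{document}
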